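\documentclass[a4paper, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newcommand{\BA}{\mathbb A}
\newcommand{\BF}{\mathbb F}
\newcommand{\BG}{\mathbb G}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CB}{\mathcal B}
\newcommand{\CE}{\mathcal E}
\newcommand{\CH}{\mathcal H}
\newcommand{\CJ}{\mathcal J}
\newcommand{\CK}{\mathcal K}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
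\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title[Andr\'e--Pink--Zannier modulo $p$]{The Andr\'e--Pink--Zannier problem in the reduction of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

Our subject is the distribution of Hecke orbits in the reduction modulo $p$ of a Siegel modular variety with parahoric level structure. The special fiber $Sh_K$ carries the Newton, the KR and the EKOR stratification. All three are refined by the partition into \emph{central leaves} \cite{Oo}, which are the fibers of the map $\Upsilon_K$ of He/Rapoport \cite{HR}. The prime-to-$p$ Hecke orbit $\CH(x)$ of a point $x$ stays inside the central leaf $C(x)$. At hyperspecial level it is dense there: this is the Hecke orbit conjecture, proved by Chai \cite{Ch} for ordinary points, and by Chai/Oort \cite{CO} and D'Addezio/van Hoften \cite{DvH} in general. Here we ask for the Zariski closure of an \emph{arbitrary subset} of $\CH(x)$.

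In characteristic zero, the Andr\'e--Pink--Zannier conjecture predicts that such a closure is a finite union of weakly special subvarieties. After work of Pink \cite{Pi} and Orr \cite{Or}, it was proved for Shimura varieties of abelian type by Richard/Yafaev \cite{RY}. These proofs rest on equidistribution or on o-minimality in the complex uniformization.

The problem in characteristic $p$ was raised by Lam/Shankar \cite{LS}, whose paper is the closest to ours. They treat \emph{ordinary} points over $\overline{\BF_p(t)}$ with \emph{big monodromy}, on Shimura varieties of Hodge type, and show that every infinite subset of the orbit is dense in a union of connected components. They expect that the assumption on the monodromy can be removed. They also point out two obstacles to a general statement. First, Newton strata are Hecke stable without being reductions of weakly special subvarieties. Second, for points over $\BF=\overline\BF_p$ the statement should be false, in view of Shankar/Tsimerman \cite{ST}.

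\smallskip

Our purpose is to prove an Andr\'e--Pink--Zannier theorem for every Newton polygon, and without the assumption of big monodromy. To deal with the first obstacle, we call an irreducible subvariety $Z$ \emph{weakly special} if it is stable under the Hecke correspondences which come from its own $\ell$-adic monodromy group $H_\ell(Z)$, for all $\ell\neq p$ (Definition \ref{def ws}). Over $\mathbb C$ this is equivalent to the usual notion. To deal with the second, we call an abelian variety $A$ \emph{balanced} if $eA[p^\infty]$ has dimension equal to half its height, for every central idempotent $e$ of $\End(A)\otimes\BQ_p$. This is automatic if $A$ has no simple factor of Albert type IV.

In the following statements $p$ is any prime, $K$ is any parahoric subgroup, and $k$ is any algebraically closed field of characteristic $p$. We write $A_x$ for a member of the chain of abelian varieties attached to $x\in Sh_K(k)$.

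\begin{theorem}\label{main}
Let $x\in Sh_K(k)$ be such that $A_x$ is balanced, and let $\Sigma$ be any subset of $\CH(x)$. Then every irreducible component of the Zariski closure of $\Sigma$ is weakly special.
\end{theorem}

For subvarieties with full monodromy, it is enough to exclude the constant isogeny classes.

\begin{theorem}\label{full}
Assume that $A_x$ is not isogenous to an abelian variety defined over $\BF$. Let $Z\subset Sh_{K,k}$ be irreducible and closed, with $H_\ell(Z)=\Sp_{2g}$ for all $\ell\ne p$. If $Z\cap\CH(x)$ is dense in $Z$, then $Z$ is an irreducible component of the closure of $C(x)$.
\end{theorem}

\begin{corollary}\label{finite}
Assume that the $\ell$-adic Galois representations of $A_x$, over a finitely generated field of definition, have Zariski dense image in $\GSp_{2g}$ for all $\ell\neq p$. Then a closed subset of $Sh_{K,k}$ which contains no irreducible component of $C(x)$ meets $\CH(x)$ in a finite set.
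\end{corollary}

For ordinary $x$ over $\overline{\BF_p(t)}$ and hyperspecial $K$, this corollary is the Siegel case of the main theorem of \cite{LS}. It shows for instance that, under its hypothesis and for hyperspecial $K$, the orbit contains only finitely many Jacobians as soon as $g\geq 2$ and $\dim C(x)>3g-3$.

We should say what is not proved. The unbalanced case is treated only in Theorem \ref{full} and in Remarks \ref{variants}. We also do not address whether the ordinary weakly special subvarieties lift to characteristic zero, a question of the same nature as Chai's Tate-linear conjecture.

\smallskip

The proof takes place on an Igusa variety. An infinitesimal automorphism of the field $k$ moves all points of $\CH(x)$ by one and the same element of the formal group of Caraiani/Scholze \cite{CS}. It therefore moves $Z$ by this element. Taking commutators with the $p$-adic monodromy of $Z$ gives infinitesimal symmetries of $Z$. After specialization to $\BF$, a trace computation shows that no subtorus of the relevant Frobenius torus centralizes these symmetries. The rational points of this torus then convert them into Hecke correspondences.

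The use of infinitesimal automorphisms of the base field is borrowed from the Mordell--Lang problem over function fields, comp.\ Abramovich/Voloch \cite{AV} and Hrushovski \cite{Hr}. The action of a Frobenius torus on a germ is Chai's local stabilizer principle \cite{Ch}, which also enters in \cite{DvH, LS}. The recognition of special subvarieties by their Hecke symmetries goes back to Edixhoven/Yafaev \cite{EY}.

The paper is organized in the following way. Section \ref{s:rec} collects what we need on Igusa varieties, monodromy and Frobenius tori. In section \ref{s:ws} we define weakly special subvarieties and pass to the Igusa variety. Section \ref{s:inf} constructs the infinitesimal symmetries, section \ref{s:tori} contains the trace computation, and section \ref{s:hecke} completes the proof of Theorem \ref{main}. In section \ref{s:full} we prove Theorem \ref{full} and Corollary \ref{finite}.

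\section{Recollections on Igusa varieties and on monodromy}\label{s:rec}

Let $G=\GSp_{2g}$. We fix a sufficiently small level $K^p=\prod_{\ell\ne p}K_\ell$, and let $Sh_K$ be the special fiber of the moduli scheme of \cite[\S 7]{HR}. Quasi-isogenies between polarized objects respect the polarizations up to a scalar. We write $\End^0=\End\otimes\BQ$. Closed subsets carry their reduced structure. We fix a prime $\ell\neq p$.

\subsection{Igusa varieties}
Fix a symmetric Newton polygon. We realize it by a principally polarized, completely slope divisible $p$-divisible group $X=\bigoplus X_\lambda$ over a finite field $\BF_q$, whose $q$-Frobenius is $q^\lambda$ on $X_\lambda$. We enlarge $q$ whenever convenient. Let $E=\End^0(X_\BF)$, and let $\tr\colon E\to\BQ_p$ be the trace on the Dieudonn\'e module. We denote by
$$\nu\in E$$
the central element which is $\lambda$ on $X_\lambda$. Let $J$ be the algebraic group over $\BQ_p$ of self-quasi-isogenies of $X_\BF$, and let $\Gamma\subset J(\BQ_p)$ be the compact open subgroup of automorphisms.

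Let $C$ be the central leaf of $X$ at hyperspecial level. Let $\Ig$ classify the points $A$ of the moduli space together with a full level structure at $\ell$ and an isomorphism $\iota\colon X\to A[p^\infty]$. Put $\CK=\Gamma\times K_\ell$. All group actions are on the right.

\begin{theorem}[{cf.\ \cite[\S\S 4.1--4.3]{CS}}]\label{CS}
{\rm a)} $\Ig$ is a perfect scheme, and is a pro-\'etale $\CK$-torsor over the perfection of $C$.

{\rm b)} For an $\BF$-algebra $R$, the set $\Ig(R)$ is unchanged if $A$ is taken up to $p$-power quasi-isogeny and $\iota$ is a quasi-isogeny. Hence the group $\CJ(R)$ of self-quasi-isogenies of $X_R$ acts on $\Ig_R$ by $\iota\mapsto\iota u$. This action commutes with that of $G(\BQ_\ell)$.

{\rm c)} If $\Spec R$ is connected, then $\End^0(X_R)=E\oplus\fn(R)$, where $\fn(R)$ is the nilpotent ideal $\bigoplus_{\lambda<\mu}\Hom(X_{\lambda,R},X_{\mu,R})\otimes\BQ$. \qed
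\end{theorem}

Let $\Omega\supset\BF$ be algebraically closed. An $\Omega$-algebra $R$ is \emph{infinitesimal} if it is local with residue field $\Omega$ and each element of its maximal ideal is nilpotent. For such $R$ we put $U(R)=\CJ(R)\cap(1+\fn(R))$. By c), the only element of $U(R)$ which commutes with $\nu$ is $1$. A sequence in $\End^0(X_R)$ is said to \emph{converge} if it converges inside a finite-dimensional $\BQ_p$-subspace.

\begin{lemma}\label{arcs}
{\rm a)} Let $R$ be an $\BF$-algebra, and let $y_1,y_2\in\Ig(R)$ agree modulo a nil ideal. Then $y_2=y_1u$ for a unique $u\in\CJ(R)$ which is $1$ modulo this ideal.

{\rm b)} Let $y=(A,\iota)$ and $y'=(A',\iota')$ be in $\Ig(\Omega)$. Assume that $\iota'=f\iota a$, with $a\in\Gamma$ and with a prime-to-$p$ quasi-isogeny $f\colon A\to A'$. Let $i_1,i_2\colon\Omega\to R$ be homomorphisms of $\BF$-algebras which agree modulo a nil ideal. If $i_2(y)=i_1(y)u$ as in {\rm a)}, then $i_2(y')=i_1(y')\,a^{-1}ua$.

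{\rm c)} Let $R$ be infinitesimal, and let $u_n\to u$ in $U(R)$. Let $\phi$ be a function on a quasi-compact open subset of $\Ig_R$. Then $u_n^*\phi=u^*\phi$ for large $n$.
\end{lemma}

\begin{proof}
a) Write $y_j=(A_j,\iota_j)$. By finite presentation, $A_1$ and $A_2$ agree modulo a nilpotent ideal. By Drinfeld's rigidity lemma, the identity lifts to a $p$-power quasi-isogeny $\rho\colon A_2\to A_1$. A quasi-isogeny of abelian schemes is determined by its reduction. Hence $\rho$ is unique, and respects the polarizations and the level structures. It follows that $u=\iota_1^{-1}\rho\,\iota_2$ is the unique solution.

b) By uniqueness, the quasi-isogeny attached to $y'$ is $i_1(f)\,\rho\, i_2(f)^{-1}$.

c) The scheme $\Ig$ is a limit over $N$, with affine transition maps, of schemes which record only the restriction of $\iota$ to $X[p^N]$. Thus $\phi$ comes from one of them. For large $n$, the element $u^{-1}u_n$ lies in $1+p^N\End(X_R)$, and so acts trivially on this scheme.
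\end{proof}

\subsection{Monodromy}
Let $Y\subset\Ig_\Omega$ be irreducible and closed, with image $Y_0\subset C_\Omega$. The irreducible components of the preimage of $Y_0$ are the $\CK$-translates of $Y$. Two distinct ones do not meet above the normal locus of $Y_0$. The stabilizer $\Delta_Y\subset\CK$ of $Y$ is the image of the fundamental group of this normal locus. We denote by $H_Y$ the identity component of the Zariski closure of the image of $\Delta_Y$ in $G(\BQ_\ell)$.

A sequence in $Y(\Omega)$ is \emph{generic} if only finitely many of its terms lie above any given proper closed subset of $Y_0$. Such a sequence is also generic at every finite level of the tower. Hence a function on an open subset of $Y$ which vanishes at almost all its terms is zero. All of this applies equally to $\Ig\times\Ig$.

\begin{theorem}\label{tate}
Let $A$ be an abelian variety over a field $k_0$ which is finitely generated over $\BF_p$, with algebraic closure $k$.

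{\rm a) (Zarhin, Mori, cf.\ \cite{Za}, \cite[ch.~XII]{MB})} The Galois module $V_\ell A$ is semisimple, with commutant $\End(A)\otimes\BQ_\ell$.

{\rm b) (Grothendieck, Deligne, cf.\ \cite[1.3.9, 3.4.1]{De})} The Zariski closure of the image of the Galois group of $k_0\BF$ in $\mathrm{GL}(V_\ell A)$ has semisimple identity component.

{\rm c) (de Jong, cf.\ \cite[Thm.~2.6]{dJ})} $\End(A[p^\infty])=\End(A)\otimes\BZ_p$.

{\rm d) (D'Addezio, cf.\ \cite[Thm.~1.1.2]{DA2})} The Galois module $\End^0(A[p^\infty]_k)$ is semisimple. \qed
\end{theorem}

In loc.\ cit., d) appears in the following form: over a smooth model of $k_0$ on which the Newton polygon is constant, the graded pieces $\mathrm{gr}_\lambda$ of the slope filtration of the $F$-isocrystal of $A$ are semisimple. The unit root $F$-isocrystal $\bigoplus \mathrm{gr}_\lambda^\vee\otimes\mathrm{gr}_\lambda$ is then semisimple too, and it corresponds to the Galois module in d).

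By b), $H_Y$ is semisimple when $\Omega=\BF$. Whenever $H_Y$ is semisimple,
\begin{equation}\label{open}
\Delta_Y\ \text{ contains an open subgroup of }\ 1\times H_Y(\BQ_\ell).
\end{equation}
Indeed, an open subgroup of $\Delta_Y$ is the product of a pro-$p$ group and a pro-$\ell$ group, and a compact Zariski dense subgroup of a semisimple group over $\BQ_\ell$ is open.

\subsection{Frobenius tori}
Let $A$ be an abelian variety over $\BF$, and let $\pi$ be the Frobenius endomorphism of a model over a finite field. The \emph{Frobenius torus} of $A$ is the identity component of the Zariski closure of $\pi^\BZ$ in the algebraic group $\End^0(A)^\times$ over $\BQ$.

\begin{theorem}[{Serre, cf.\ \cite{Se}, \cite[\S 4.2]{DA1}}]\label{serre}
Let $\mathbf G$ be the identity component of the $\ell$-adic algebraic monodromy group of an abelian scheme over a normal variety over $\BF_q$. There is a dense open subset of $\mathbf G$ with the following property. If the Frobenius element of a closed point lies in it, then the Frobenius torus of this point is a maximal torus of $\mathbf G$. \qed
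\end{theorem}

For $y\in\Ig(\BF)$, let $T_y$ be the Frobenius torus of $A_y$. By means of the level structures, $T_{y,\BQ_p}\subset J$ and $T_{y,\BQ_\ell}\subset G$. The Frobenius automorphism of $\BF$ over a large $\BF_q$ sends $y$ to
\begin{equation}\label{frob}
y\cdot(\pi q^{-\nu},\pi),\qquad (\pi q^{-\nu},\pi)\in\Gamma\times K_\ell .
\end{equation}

\begin{lemma}\label{span}
We have $\nu\in\Lie T_y\otimes\BQ_p$. If $S\subset T_y$ is a subtorus over $\BQ$ with $\tr(\nu s)=0$ for all $s\in\Lie S$, then $S=1$.
\end{lemma}

\begin{proof}
Fix an embedding $\overline\BQ\to\overline\BQ_p$. The rule $\chi\mapsto v_p(\chi(\pi))/v_p(q)$ defines an element of $X_*(T_y)_\BQ$ whose derivative is $\nu$. Its Galois conjugates span $X_*(T_y)_\BQ$. For if a character $\chi$ kills all of them, then $\chi(\pi)$ is a unit whose complex absolute values are all equal. It is thus a root of unity, and $\chi$ is trivial.

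The trace form on $X_*(T_y)_\BQ$ is positive definite and Galois invariant. The Galois stable subspace $X_*(S)_\BQ$ is orthogonal to $\nu$, hence to all its conjugates, hence is zero.
\end{proof}

Let $\fS_y$ be the spectrum of the henselization of the local ring of $\Ig_\BF$ at $y$. It is the perfection of a noetherian scheme. It does not change if full level structures are added at all remaining primes. On that larger tower $J(\BQ_p)\times G(\BA_f^p)$ acts, and $T_y(\BQ)$ fixes the chosen lift of $y$. Therefore $T_y(\BQ)$ acts on $\fS_y$. By Lemma \ref{arcs} a), the points of $\fS_y$ in an infinitesimal $\BF$-algebra $R$ are the $yu$ with $u\in U(R)$. An element $t\in T_y(\BQ)$ sends $yu$ to $y\,t^{-1}ut$.

\begin{lemma}\label{stab}
Let $\fY\subset\fS_y$ be irreducible and closed, and let $Y$ be the closure of its image in $\Ig_\BF$. Then $T_{y,\BQ_\ell}$ normalizes $H_Y$. The centralizer of $H_Y$ in $T_{y,\BQ_\ell}$ is defined over $\BQ$, and its rational points act trivially on $\fY$.
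\end{lemma}

\begin{proof}
Let $Y_0$ and the image of $y$ be defined over $\BF_q$. Only finitely many components of the preimage of $Y_0$ pass through $y$. So, by \eqref{frob}, some power of Frobenius carries $Y$ to its translate by the same power of $(\pi q^{-\nu},\pi)$. Hence an open subgroup of the arithmetic $\ell$-adic monodromy group of $Y_0$ is topologically generated by the geometric one and a power of $\pi$. This gives the first assertion.

Let $\xi$ be a geometric generic point of $\fY$. Specialization embeds $D=\End^0(A_\xi)$ into $\End^0(A_y)$, compatibly with all level structures and with $\iota$. By Theorem \ref{tate} a), the centralizer in question is $T_y\cap D^\times$, which is defined over $\BQ$. A rational point of it is a self-quasi-isogeny of $A_\xi$, and so fixes $\xi$ as a point of the tower. Since $\fY$ is reduced, it fixes the morphism from $\fY$ to the tower, and hence its lift to $\fS_y$.
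\end{proof}

\section{Weakly special subvarieties}\label{s:ws}

\subsection{Definitions}
Let $Sh_K^{(\ell)}\to Sh_K$ be the $K_\ell$-torsor of full level structures at $\ell$. It carries an action of $G(\BQ_\ell)$. For an irreducible closed subset $Z\subset Sh_{K,k}$, choose an irreducible component $Z^{(\ell)}$ of its preimage. Let $H_\ell(Z)$ be the identity component of the Zariski closure of the stabilizer of $Z^{(\ell)}$ in $K_\ell$. This is the connected geometric monodromy group of $Z$. For an algebraic group $H$, let $H(\BQ_\ell)^+$ be the subgroup generated by the unipotent elements.

\begin{definition}\label{def ws}
$Z$ is \emph{weakly special} if $Z^{(\ell)}$ is stable under $H_\ell(Z)(\BQ_\ell)^+$ for every prime $\ell\neq p$.
\end{definition}

Let $A$ be an abelian variety over $k$. Let $e_v$ be the primitive idempotents of the center of $\End(A)\otimes\BQ_p$, and let $d_v$ and $h_v$ be the dimension and the height of $e_vA[p^\infty]$. Put
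\begin{equation*}
\kappa_A=\sum\nolimits_v\Big(\frac{d_v}{h_v}-\frac12\Big)e_v .
\end{equation*}
Then $A$ is balanced if and only if $\kappa_A=0$. This depends only on the isogeny class of $A$.

\begin{remarks}
(1) If $A$ has no factor of type IV, then the Rosati involution fixes each $e_v$. So $e_vA[p^\infty]$ is isogenous to its dual, and $A$ is balanced. An abelian variety defined over $\BF$ is balanced only if it is supersingular.

(2) Isogenies of $p$-power degree cannot be allowed in Theorem \ref{main}. If $x$ is a geometric generic point of any curve over $\BF_q$, then its iterates under the $q$-Frobenius are dense in this curve.
\end{remarks}

\subsection{Passage to the Igusa variety}
The next three sections are devoted to the following result.

\begin{theorem}\label{core}
Let $\tilde Z\subset\Ig_k$ be irreducible and closed, and put $H=H_{\tilde Z}$. Assume that $\tilde Z$ contains a generic sequence $(x_n)$ whose abelian varieties are related to each other by prime-to-$p$ quasi-isogenies.

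{\rm a)} If these abelian varieties are balanced, then $\tilde Z$ is stable under $H(\BQ_\ell)^+$.

{\rm b)} The same holds if $H=\Sp_{2g}$ and the $x_n$ do not lie in $\Ig(\BF)$.

{\rm c)} If $H=1$, then $\tilde Z$ is a point.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}, granting Theorem \ref{core}]
The orbit $\CH(x)$ is defined over a countable algebraically closed field, so we may assume that $k$ is countable. Let $Z$ be an irreducible component of the closure of $\Sigma$. It has only countably many closed subsets, and therefore contains a generic sequence of points of $\CH(x)$.

Take $X$ with the Newton polygon of $x$, and choose a quasi-isogeny from $X_k$ to the chain of $p$-divisible groups of $x$. Given $(A,\iota)$, we may modify $A$ by $p$-power quasi-isogenies so as to obtain a chain of abelian schemes with these $p$-divisible groups. This defines a $G(\BQ_\ell)$-equivariant morphism
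$$r\colon\Ig_k\to Sh^{(\ell)}_{K,k},$$
which is invariant under an open subgroup $\Gamma'\subset\Gamma$. The quotient $C'=\Ig_k/(\Gamma'\times K_\ell)$ does not depend on $\ell$. The induced map $C'\to Sh_{K,k}$ has finite fibers and image $C(x)$.

Lift $x$ to $C'$, and apply to this lift the Hecke correspondences which produce our sequence. We obtain lifts of the sequence whose abelian varieties are related by prime-to-$p$ quasi-isogenies. A subsequence of these lifts is generic in an irreducible closed subset $Z'\subset C'$, and $Z'$ dominates $Z$. Let $\tilde Z$ be a component of the preimage of $Z'$, and lift the subsequence to $\tilde Z$. The closure of $r(\tilde Z)$ is a component $Z^{(\ell)}$. Since $Z'\to Z$ is dominant and quasi-finite, $H_\ell(Z)=H_{\tilde Z}$. Now Theorem \ref{core} a) applies, for every $\ell$.
\end{proof}

\section{Infinitesimal symmetries}\label{s:inf}

\subsection{The set-up}
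We keep the notation of Theorem \ref{core}. Put $\Delta=\Delta_{\tilde Z}$. Let $\Delta_p\subset\Gamma$ be its projection, and let $M\subset J$ be the Zariski closure of $\Delta_p$. Let $Z_0\subset C_k$ be the image of $\tilde Z$.

From now on, $x=(A,\iota)$ denotes a term of the sequence which lies above the normal locus of $Z_0$. Write $x_n=(A_n,f_n\iota a_n)$, where $f_n\colon A\to A_n$ is a prime-to-$p$ quasi-isogeny and $a_n\in\Gamma$. Since $\Gamma$ is compact, we may pass to a subsequence and assume that
$$a_n\to a\in\Gamma .$$

Let $B\subset\Ig_\BF$ be the closure of the image of $x$, and let $B_0$ be its image in $C_\BF$. We may assume that $B_0$ is defined over $\BF_q$. Then $A$ is defined over $k_0=\BF_q(B_0)$. The points $x_n$, and hence $\tilde Z$, are defined over the algebraic closure of $k_0$. We may thus assume that this algebraic closure is $k$. Let $k^s\subset k$ be the separable closure of $k_0$, and let $k_1/k_0$ be a finite extension over which $Z_0$ is defined.

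We spread $\tilde Z$ out over $B$. Let
$$\CZ\subset\Ig_\BF\times\Ig_\BF$$
be the closure of the image of $\{x\}\times\tilde Z$. It is irreducible, lies over $B$, and is stable under $1\times\Delta$. For $y\in B(R)$, we put $\CZ_y(R)=\{y'\in\Ig(R)\mid (y,y')\in\CZ(R)\}$. We may assume that the image $\CZ_0\subset (C\times C)_\BF$ is defined over $\BF_q$. Let $\Pi\subset\CK\times\CK$ be the image of the arithmetic fundamental group of its normal locus.

\begin{lemma}\label{mono}
An open subgroup of $\Pi$ contains $1\times\Delta$ and consists of pairs $(\gamma,\delta\gamma)$, where $\delta\in\Delta$ and $\gamma$ normalizes $\Delta$. The group $H$ is semisimple. The fiber of $\CZ$ over $x$ is a finite union of Galois conjugates of $\tilde Z$.
\end{lemma}

\begin{proof}
The Galois group of $k_1(Z_0)$ maps onto an open subgroup of $\Pi$. An element $\sigma$ maps to a pair $(\gamma,\gamma')$ with $\sigma x=x\gamma$ and $\sigma\tilde Z=\tilde Z\gamma'$. The elements which are trivial on $k$ give $1\times\Delta$. Both $\sigma\tilde Z$ and $\tilde Z\gamma$ contain the point $x\gamma$, which lies above the normal locus of $Z_0$. Hence
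\begin{equation}\label{sigmaZ}
\sigma\tilde Z=\tilde Z\gamma ,
\end{equation}
and $\gamma'\gamma^{-1}\in\Delta$. Since $\sigma$ commutes with $\CK$, the stabilizer of $\sigma\tilde Z$ is $\Delta$. So $\gamma$ normalizes $\Delta$.

It follows that $H$ is normal in the connected geometric monodromy group of $\CZ_0$. It is therefore semisimple, by Theorem \ref{tate} b). Finally, the fiber over $x$ is the union of the conjugates of $\tilde Z$ over the function field of $B$. By \eqref{sigmaZ}, there are finitely many of them.
\end{proof}

\subsection{Transport}
Let $B_0^\circ\subset B_0$ be a dense affine open subset with an \'etale map to affine space, and let $B^\circ=\Spec\CB$ be its preimage in $B$. Then $\CB$ is the perfection of a domain $\CB_0$ which is ind-\'etale over $B_0^\circ$. For $N\geq0$, put
$$\CB_N=\CB_0^{p^N},\qquad \CE_N=\CB\otimes_{\CB_N}\CB,\qquad R_N=k\otimes_{(k^s)^{p^N}}k .$$
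The same set of monomials in the coordinates is a basis of $\CB$ over $\CB_N$ and of $k$ over $(k^s)^{p^N}$. Hence $\CE_N$ is free over its first factor, and $k\otimes_\CB\CE_N=R_N$. The ring $R_N$ is an infinitesimal $k$-algebra through its first factor.

The two factors give points $b_1,b_2\in B(\CE_N)$ which agree modulo a nil ideal. By Lemma \ref{arcs} a), we have $b_2=b_1u_N$ with $u_N\in\CJ(\CE_N)$.

\begin{proposition}\label{transport}
Let $R$ be an infinitesimal $\BF$-algebra. Let $y\in B^\circ(R)$ and $u\in U(R)$ be such that $yu\in B(R)$. Then
$$\CZ_{yu}(R)=\CZ_y(R)\cdot a^{-1}ua .$$
\end{proposition}

\begin{proof}
By symmetry, it suffices to prove the inclusion $\supset$. The two homomorphisms $\CB\to R$ given by $y$ and $yu$ agree modulo a nil ideal. For large $N$, they agree on the $p^N$-th powers of the functions on $B_0^\circ$, and then on the ind-\'etale extension $\CB_N$. So $(y,yu)$ is a specialization of $(b_1,b_2)$, and $u$ is a specialization of $u_N$. It is therefore enough to show that
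$$\mu\colon\CZ\times_{B,b_1}\Spec\CE_N\to\Ig_\BF\times\Ig_\BF,\qquad (b_1,y')\mapsto(b_2,\;y'a^{-1}u_Na)$$
factors through $\CZ$. On topological spaces, $\mu$ is the projection to $\CZ$.

Let $\phi$ be a function on an affine open subset of the target which vanishes on $\CZ$. Expand $\mu^*\phi$ in a basis of $\CE_N$ over $\CB$. The coefficients are functions on an open subset of $\CZ$. Their values at $(x,x_n)\in\CZ(k)$ are the coordinates of
$$\phi\big(i_2(x),\;i_1(x_n)\,a^{-1}u_Na\big)\in R_N,$$
where $i_1,i_2\colon k\to R_N$ are the two factors. By Lemma \ref{arcs} c), we may replace $a$ by $a_n$ here when $n$ is large. By Lemma \ref{arcs} b), the expression then becomes
$$\phi\big(i_2(x),i_2(x_n)\big)=i_2\big(\phi(x,x_n)\big)=0 .$$
Since $(x_n)$ is generic, the coefficients vanish on $\{x\}\times\tilde Z$, and hence on $\CZ$. Thus $\mu^*\phi=0$.
\end{proof}

\subsection{The groups $W_y$}
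For $y\in B^\circ(\BF)$ and an infinitesimal $\BF$-algebra $R$, let $W_y(R)$ be the stabilizer of $\CZ_y(R)$ in $U(R)$. It is normalized by $\Delta_p$. By Lemma \ref{arcs} c), it is closed under limits of convergent sequences.

\begin{corollary}\label{comm}
Let $u\in U(R)$ be such that $yu\in B(R)$, and put $v=a^{-1}ua$. Then $v\delta v^{-1}\delta^{-1}\in W_y(R)$ for all $\delta\in\Delta_p$.
\end{corollary}

\begin{proof}
The element $v$ carries $\CZ_y(R)$ onto $\CZ_{yu}(R)$, and $\Delta$ preserves both sets. The $\ell$-component of an element of $\Delta$ cancels in the commutator.
\end{proof}

We do not know in advance that $\Delta_p$ is open in $M(\BQ_p)$. The next lemma is a substitute.

\begin{lemma}\label{lazard}
There are an integer $m\geq1$ and a compact open subgroup $M^\circ\subset M(\BQ_p)\cap\Gamma$, both independent of $R$, such that $tw^mt^{-1}\in W_y(R)$ for all $t\in M^\circ$ and $w\in W_y(R)$.
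\end{lemma}

\begin{proof}
We have $\fn(R)^{2g}=0$. By the Campbell--Hausdorff formula, there is an integer $m$ depending only on $g$ such that $\exp(m\xi)\in W_y(R)$ for all $\xi$ in the $\BZ$-span of $\log W_y(R)$, cf.\ \cite[ch.~6, \S B]{Sg}. By taking limits, the same holds for $\xi$ in the $\BZ_p$-span $\Lambda$.

Let $\mathcal O$ be the $\BZ_p$-span of the elements $\delta\otimes\delta^{-1}$, $\delta\in\Delta_p$, in the finite-dimensional algebra $E\otimes E^{\rm op}$. Then $\Lambda$ is an $\mathcal O$-module. By Zariski density, $t\otimes t^{-1}$ lies in $\mathcal O\otimes\BQ$ for all $t\in M(\BQ_p)$. It therefore lies in $\mathcal O$ for $t$ close to $1$. For such $t$, we get $tw^mt^{-1}=\exp(m\,t(\log w)t^{-1})\in W_y(R)$.
\end{proof}

\section{Frobenius tori in the fibers}\label{s:tori}

A point $z=(y,y')\in\CZ(\BF)$ is called \emph{good} if $y\in B^\circ$ and $z$ lies above the normal locus of $\CZ_0$. Let $T_z\subset T_y\times T_{y'}$ be the Frobenius torus of $A_y\times A_{y'}$. Let
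$$T'_z\subset T_{y'}$$
be the identity component of the kernel of $T_z\to T_y$. It is a torus over $\BQ$. We denote by $\mathbf G$ the identity component of the Zariski closure of the image of $\Pi$ in $(G\times G)(\BQ_\ell)$. It contains $H=1\times H$ as a normal subgroup.

\begin{lemma}\label{fibertorus}
Let $z$ be good. Then $T'_{z,\BQ_p}\subset M$ and $T'_{z,\BQ_\ell}\subset H$. If $T_z$ is a maximal torus of $\mathbf G$, then $T'_z$ is a maximal torus of $H$. If $Y\subset\CZ_y$ is irreducible, closed and contains $y'$, then $H_Y\subset H$.
\end{lemma}

\begin{proof}
Consider the algebraic subgroup of $J\times J$ of pairs $(\gamma,\delta\gamma)$, where $\delta\in M$ and $\gamma$ normalizes $M$. It contains $(q^\nu,q^\nu)$, since $\nu$ is central. By \eqref{frob} and Lemma \ref{mono}, it contains a power of the Frobenius endomorphism of $A_y\times A_{y'}$. Hence it contains $T_z$, which gives $T'_z\subset M$. The same argument at $\ell$ shows that $T'_z$ is the identity component of $T_z\cap H$. This proves the first two assertions.

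Let $\delta\in\Delta_Y$. Then $\CZ$ and $\CZ\cdot(1,\delta)$ meet above the normal locus of $\CZ_0$. So they are equal, and $(1,\delta)\in\Pi$. By Lemma \ref{mono}, an open subgroup of $\Delta_Y$ lies in $\Delta$.
\end{proof}

For a good point $z$, let $S_z\subset T'_z$ be the largest subtorus over $\BQ$ which centralizes $W_y(R)$ for all infinitesimal $\BF$-algebras $R$. Our aim is to show that $S_z$ is small.

\begin{lemma}\label{cent}
The torus $aS_{z,\BQ_p}a^{-1}$ centralizes every $u\in U(R)$ with $yu\in B(R)$.
\end{lemma}

\begin{proof}
Put $v=a^{-1}ua$, and let $\mathcal A\subset\End^0(X_R)$ be the $\BQ_p$-span of $W_y(R)$. It is an algebra, stable under conjugation by $\Delta_p$ and centralized by $S_z$. By Corollary \ref{comm}, $\delta v^{-1}\delta^{-1}\in v^{-1}\mathcal A$ for $\delta\in\Delta_p$. So the subspace $v^{-1}\mathcal A$ is stable under $\Delta_p$. The conjugation action of $J$ on $\End^0(X_R)$ is algebraic, since it factors through $E\otimes E^{\rm op}$. Hence $v^{-1}\mathcal A$ is stable under $M$, and in particular under $S_z$.

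Let $e$ be the component of weight zero of $v^{-1}$ with respect to $S_z$. Then $e=v^{-1}c$ with $c\in\mathcal A$. Moreover $e\in1+\fn(R)$, so that $e$ and $c$ are invertible. Both are fixed by $S_z$. Therefore so is $v=ce^{-1}$.
\end{proof}

\begin{lemma}\label{trace}
Let $y\in B^\circ(\BF)$. Let $c\in E$ commute with all $u\in U(R)$ such that $yu\in B(R)$, for all $R$. Then
$$\tr\big((\nu-\tfrac12)c\big)=\tr(\kappa_Ac),$$
where $\End(A)\otimes\BQ_p$ is embedded into $E$ by means of $\iota$.
\end{lemma}

\begin{proof}
We identify $E$ with $\End^0(A[p^\infty]_k)$, and first show that $c$ lies in the subspace
$$E^s=\End^0(A[p^\infty]_{k^s}).$$
We may assume that $c\in\End(X)$. It defines an endomorphism of the $p$-divisible group of the universal abelian scheme over $\CB$. This abelian scheme is defined over $\CB_0$, and $u_0\in\Aut(X_{\CE_0})$ is the corresponding descent datum. By faithfully flat descent, it suffices to show that $cu_0=u_0c$.

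Let $\fm\subset\CB_0$ be the maximal ideal of $y$. Over the infinitesimal algebra $\CE_0/\fm^n\CE_0$, we have $b_1=yu'$ and $b_2=yu''$, and so $u_0=u'^{-1}u''$ commutes with $c$. Now $\CE_0$ is free over $\CB_0$. Also $\bigcap\fm^n=0$, because $\CB_0$ embeds into a strict henselization of $B_0^\circ$. So $\CE_0$ embeds into the product of the $\CE_0/\fm^n\CE_0$, and $cu_0=u_0c$.

Consider the Galois group of a finite separable extension of $k_0$ over which all endomorphisms of $A_k$ are defined. It acts semisimply on $E^s$ by Theorem \ref{tate} d), with invariants $\End(A_k)\otimes\BQ_p$ by Theorem \ref{tate} c). The linear form
$$\tau(c)=\tr\big((\nu-\tfrac12-\kappa_A)c\big)$$
is Galois invariant. On the semisimple algebra $\End(A_k)\otimes\BQ_p$, it vanishes on commutators. It vanishes on the center by the definition of $\kappa_A$, since $d_v/h_v$ is the mean slope of $e_vA[p^\infty]$. Thus $\tau$ vanishes on the invariants of $E^s$. By semisimplicity, it vanishes on $E^s$.
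\end{proof}

\begin{proposition}\label{small}
Let $z$ be good, and assume that $T'_z$ is a maximal torus of $H$. In case {\rm a)} of Theorem \ref{core}, we have $S_z=1$. In case {\rm b)}, we have $S_z\neq T'_z$.
\end{proposition}

\begin{proof}
Let $s\in\Lie S_z$. Then $\tr s=0$, because $H\subset\Sp_{2g}$. By Lemma \ref{cent}, we may apply Lemma \ref{trace} to $c=asa^{-1}$. Since $\nu$ is central, this gives
\begin{equation}\label{key}
\tr(\nu s)=\tr(a^{-1}\kappa_Aa\cdot s).
\end{equation}
In case a) the right hand side is zero, and $S_z=1$ by Lemma \ref{span}.

In case b), assume that $S_z=T'_z$. This is a maximal torus of $\Sp_{2g}$, so it is the identity component of the kernel of the multiplier on $T_{y'}$. Hence $\nu-\frac12\in\Lie S_z\otimes\BQ_p$. By Lemma \ref{cent}, every $u$ with $yu\in B(R)$ commutes with $\nu$, and so is trivial. Taking $R=\CB/\fm\CB$, we see that $B$ is a point. This contradicts $x\notin\Ig(\BF)$.
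\end{proof}

\section{Hecke invariance}\label{s:hecke}

\subsection{Unipotent orbits through good points}

\begin{proposition}\label{unip}
Let $z=(y,y')$ be good, and let $H_1$ be a $\BQ_\ell$-simple factor of $H$. Assume that there is a cocharacter $\chi\colon\BG_m\to T'_z\cap H_1$ over $\BQ_\ell$ which does not factor through $S_z$. Then there is a non-zero nilpotent $N\in\Lie H_1$ such that
$$\big(y,\;y'\exp(sN)\big)\in\CZ\qquad\text{for all }s\in\BQ_\ell .$$
\end{proposition}

\begin{proof}
Let $m$ and $M^\circ$ be as in Lemma \ref{lazard}. Let $\Theta$ be the group of $t\in T'_z(\BQ)$ which lie in $M^\circ$ at $p$ and preserve the level structure of $y'$ outside $p\ell$. It embeds into $\Gamma\times G(\BQ_\ell)$ and fixes $y'$. The torus $T'_z$ preserves a polarization, so it is anisotropic over $\BQ$. Thus $T'_z(\BQ)\backslash T'_z(\BA_f)$ is compact, and $\Theta$ is cocompact in $T'_z(\BQ_\ell)$.

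Let $\fY\subset\fS_{y'}$ be the scheme-theoretic intersection of the preimages of the translates $\CZ_y\,t$, for $t\in\Theta$. All these schemes are perfect, so $\fY$ is perfect, and in particular reduced. For $w\in W_y(R)$ and $t\in\Theta$, Lemma \ref{lazard} gives $y'w^mt^{-1}=y'\,tw^mt^{-1}\in\CZ_y(R)$. Therefore
\begin{equation}\label{inY}
y'w^m\in\fY(R)\qquad\text{for all }w\in W_y(R).
\end{equation}

Let $\fY_1,\dots,\fY_r$ be the irreducible components of $\fY$, and let $Y_i\subset\CZ_y$ be the closure of the image of $\fY_i$. A subgroup $\Theta'\subset\Theta$ of finite index stabilizes each $Y_i$. By Lemmas \ref{fibertorus} and \ref{stab}, the groups $H_{Y_i}$ lie in $H$ and are normalized by $T'_z$.

Let $S$ be the identity component of their common centralizer in $T'_z$. By Lemma \ref{stab}, $S$ is defined over $\BQ$, and $S(\BQ)$ acts trivially on each $\fY_i$, hence on $\fY$. By \eqref{inY}, $S(\BQ)$ commutes with $w^m$ for all $w\in W_y(R)$, and hence with $w=\exp(\frac1m\log w^m)$. Since $S(\BQ)$ is Zariski dense in $S$, we get $S\subset S_z$.

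Consequently $\chi$ acts non-trivially on $\Lie H_Y$ for some $Y=Y_i$. The non-zero weight spaces of $\chi$ in $\Lie H$ lie in $\Lie H_1$. So $T'_z(\BQ_\ell)$ acts on $\mathfrak a=\Lie H_Y\cap\Lie H_1$ with unbounded image, and the same holds for its cocompact subgroup $\Theta'$. This group is simultaneously diagonalizable over $\overline\BQ_\ell$, so some $t\in\Theta'$ has an eigenvalue of absolute value $<1$ on $\mathfrak a$. Choose $N\neq0$ in $\mathfrak a$ with $\Ad(t)^nN\to0$. Then $N$ is nilpotent. For $s\in\BQ_\ell$ we have
$$\exp(sN)=t^{-n}\exp\big(s\Ad(t)^nN\big)\,t^n .$$
For large $n$ the middle factor stabilizes $Y$, by \eqref{open}. Hence $\exp(sN)$ stabilizes $Y$. Since $y'\in Y\subset\CZ_y$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{core}}
We begin with a) and b). The group $\mathbf G$ is the almost direct product of $H$ and its connected centralizer, and $\Pi$ contains an open subgroup of $H(\BQ_\ell)$. Consider the elements of $\Pi$ whose $\ell$-component
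\begin{itemize}
\item lies in the open subset of $\mathbf G$ given by Theorem \ref{serre}, and
\item has as connected centralizer in $H$ a maximal torus which contains a maximal split torus.
\end{itemize}
This set has non-empty interior. By the Chebotarev density theorem, every dense open subset of $\CZ_0$ contains the image of a good point whose Frobenius element lies in it. As $\BF$ is countable, there is a generic sequence $(z_j)$ of such points in $\CZ$. By Lemma \ref{fibertorus}, each $T'_{z_j}$ is a maximal torus of $H$ which contains a maximal split torus.

Let $H_1$ be an isotropic $\BQ_\ell$-simple factor of $H$. By Proposition \ref{small}, the hypothesis of Proposition \ref{unip} holds at each $z_j$. In case a) any non-trivial cocharacter of $T'_{z_j}\cap H_1$ will do. In case b) we have $H_1=H$, and the torus $T'_{z_j}$ is split and different from $S_{z_j}$. We obtain nilpotent elements $N_j\in\Lie H_1$. After scaling and passing to a subsequence, they converge to a nilpotent element $N\neq0$.

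Fix $s\in\BQ_\ell$ and an open subgroup $\CK'\subset\CK\times\CK$. For large $j$ we have
$$z_j\cdot(1,\exp(sN))\in z_j\cdot(1,\exp(sN_j))\,\CK'\subset\CZ\CK' .$$
The condition $z\cdot(1,\exp(sN))\in\CZ\CK'$ on $z$ is closed and comes from a finite level. Since $(z_j)$ is generic, it holds on all of $\CZ$. Letting $\CK'$ shrink, we see that $1\times\exp(\BQ_\ell N)$ stabilizes $\CZ$.

This group therefore permutes the finitely many components of the fiber of $\CZ$ over $x$, cf.\ Lemma \ref{mono}. Being divisible, it stabilizes $\tilde Z$. So the stabilizer of $\tilde Z$ in $H_1(\BQ_\ell)$ is unbounded, and it is open by \eqref{open}. By a theorem of Tits \cite{Pr}, an unbounded open subgroup of $H_1(\BQ_\ell)$ contains $H_1(\BQ_\ell)^+$. As $H_1$ varies, these groups generate $H(\BQ_\ell)^+$. This proves a) and b).

For c), let $z=(y,y')$ be good. Let $\fY$ be an irreducible component of maximal dimension of the preimage of $\CZ_y$ in $\fS_{y'}$. Its dimension is at least $\dim\tilde Z$. Since $H=1$, Lemmas \ref{fibertorus} and \ref{stab} show that $T_{y'}(\BQ)$ acts trivially on $\fY$. So if $y'u\in\fY(R)$, then $u$ commutes with $\nu$, and $u=1$. Apply this to the quotient $R$ of the local ring of $\fY$ by a finitely generated ideal whose radical is the maximal ideal. We get $R=\BF$, so the maximal ideal is finitely generated. In a perfect ring it equals its own square, and hence it is zero. Thus $\dim\tilde Z=0$. \qed

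\begin{remarks}\label{variants}
(1) In Theorem \ref{core} a), it suffices to assume that $\kappa_A\in O\otimes\BQ_p$, where $O$ is an algebra of quasi-endomorphisms of the abelian scheme over $\tilde Z$ for which the $f_n$ are $O$-linear. Indeed, the $a_n$ then commute with $O$, and so does $a$. For $o\in O$ and $s\in\Lie T'_z$, the rational number $\tr(os)$ may be computed at $\ell$. It is zero, because $o$ commutes with the semisimple group $H$. So the right hand side of \eqref{key} still vanishes. This is the typical situation on a unitary Shimura variety.

(2) Theorem \ref{main} extends to the special fiber of any integral model of a Shimura variety of Hodge type which has a finite, Hecke equivariant map to $Sh_K$. Such a map does not change $H_\ell(Z)$, and only finitely many components of the $\ell$-adic tower lie over a given one. These are all preserved by $H_\ell(Z)(\BQ_\ell)^+$, which has no proper subgroup of finite index.
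\end{remarks}

\section{The case of full monodromy}\label{s:full}

Here we use the Hecke orbit theorem, in the following form.

\begin{theorem}[{cf.\ \cite{CO}, and \cite[Thm.~I]{DvH} with the remarks following it}]\label{HO}
A non-empty closed subset of $C_\BF$ which is stable under the Hecke correspondences from $G(\BA_f^p)$ has the same dimension as $C$. \qed
\end{theorem}

\begin{lemma}\label{sp}
The same holds for a non-empty closed subset $Y\subset C_\BF$ which is stable under the Hecke correspondences from $\Sp_{2g}(\BQ_\ell)$ for all $\ell\ne p$.
\end{lemma}

\begin{proof}
We may assume that $Y$ is equi-dimensional and defined over $\BF_q$. Its preimage in the prime-to-$p$ tower is stable under $\Sp_{2g}(\BA_f^p)K^p$, which is a normal subgroup of $G(\BA_f^p)$. The translate of this preimage by $h\in G(\BA_f^p)$ is therefore the preimage of a closed subset $Y_h$, again defined over $\BF_q$.

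The two projections of a prime-to-$p$ Hecke correspondence have the same degree. They extend to finite maps of minimal compactifications, and respect the ample Hodge line bundle. Hence the closures of all $Y_h$ have the same degree. There are only finitely many equi-dimensional closed subsets of given degree over $\BF_q$. So the union of the $Y_h$ is a finite union, and Theorem \ref{HO} applies to it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{full}]
Construct $Z'\subset C'$ and $\tilde Z$ as in section \ref{s:ws}. The variety $\CZ_0$ of section \ref{s:inf} may be chosen independently of $\ell$. By Theorem \ref{core} b), the preimage $\CZ\cdot(\CK\times\CK)$ of $\CZ_0$ is stable under $1\times\Sp_{2g}(\BQ_\ell)$, for every $\ell\neq p$. So Lemma \ref{sp} applies to the non-empty fibers of $\CZ_0\to B_0$ over $\BF$-points. A general such fiber has dimension $\dim Z'=\dim Z$. Hence $\dim Z=\dim C=\dim C(x)$. As $Z$ lies in the closure of $C(x)$, it is an irreducible component of this closure.
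\end{proof}

\begin{proof}[Proof of Corollary \ref{finite}]
If the intersection is infinite, its closure has an irreducible component $Z$ of positive dimension. By Theorem \ref{core} c), $H_\ell(Z)\neq1$ for every $\ell$. By Lemma \ref{mono}, $H_\ell(Z)$ is normalized by an open subgroup of the Galois image of an abelian variety isogenous to $A_x$. It is therefore normal in $\GSp_{2g}$, and so equals $\Sp_{2g}$. The hypothesis also shows that $A_x$ is not isogenous to an abelian variety over $\BF$. By Theorem \ref{full}, $Z$ contains an irreducible component of $C(x)$, which was excluded.
\end{proof}

\end{document}
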